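# Toda's theorem over the reals without compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every problem in the Blum–Shub–Smale polynomial hierarchy over ℝ can be decided in polynomial time with one query for the number of connected components of a real hypersurface. This solves a problem of Basu and Zell, who proved a real analogue of Toda's theorem for a compact fragment of the hierarchy. In the Turing model, we deduce that the theory of the reals with any fixed number of alternations lies in a single level of the counting hierarchy. The best previous bound grew linearly with the number of alternations. The proof combines the uniform Łojasiewicz perturbation of Parusiński and Szafraniec with a new isolation theorem over ℝ.

## 1. Introduction

A language $L\subseteq\bigsqcup_n\mathbb R^n$ belongs to $\mathrm{PH}_{\mathbb R}$ if
$$x\in L\iff Q_1y^1\cdots Q_ky^k:\ M\text{ accepts }(x,y^1,\dots,y^k).$$
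Here $k$ is fixed, each $Q_i$ quantifies polynomially many real variables, and $M$ is a polynomial-time real machine [BCSS].

### Previous results

Toda [To] proved that $\mathrm{PH}\subseteq\mathrm P^{\#\mathrm P}$. Basu and Zell [BZ] proved the real analogue
$$\mathrm{PH}^c_{\mathbb R}\subseteq \mathrm P_{\mathbb R}^{\#\mathrm P_{\mathbb R}^\dagger}.$$
The oracle $\#\mathrm P^\dagger_{\mathbb R}$ returns all Betti numbers of a fibre of a polynomial-time decidable set. In the *compact* hierarchy $\mathrm{PH}^c_{\mathbb R}$, all variables range over spheres and $M$ must accept a closed set. The complex and algebraic analogues [Ba, BaP] have similar restrictions.

Basu and Zell pose as an open problem the replacement of $\mathrm{PH}^c_{\mathbb R}$ by $\mathrm{PH}_{\mathbb R}$ [BZ, §1.3]. They also identify the obstacle. Compact approximations require infinitesimals, and it is not known how to replace these efficiently by sufficiently small real numbers. The difficulty is specific to real inputs: for binary inputs, counting components is already PSPACE-hard [BC].

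For binary inputs and machines without real constants, the levels of the hierarchy are written $\Sigma_k\mathbb R$ [SS]. The counting hierarchy is defined by $\mathsf C_0\mathsf P=\mathsf P$ and $\mathsf C_{j+1}\mathsf P=\mathsf{PP}^{\mathsf C_j\mathsf P}$. Following work of Andrews, Garg and Schost on the Nullstellensatz [AGS], Meiburg [Mei] proved
$$\Sigma_k\mathbb R\subseteq\mathsf C_{9k+17}\mathsf P.$$
OpenAI [OAI] independently placed $\Sigma_2\mathbb R$ in the counting hierarchy.

### New results

**Theorem A.** Let $L\in\mathrm{PH}_{\mathbb R}$ be defined by a machine without real constants. Given $1^n$, a Turing machine can compute in polynomial time a number $\ell=n^{O(1)}$ and a nonnegative integer polynomial $F(x,w,z)$ of degree at most 4 with the following properties. For every $x\in\mathbb R^n$ the set
$$W(x)=\{w:\ \exists z\ F(x,w,z)=0\}$$
is finite, and
$$x\in L\iff \bigl(-|W(x)|\bmod 2^{\ell+1}\bigr)>2^{\ell-1}.$$

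**Theorem B.** $\mathrm{PH}_{\mathbb R}\subseteq \mathrm P_{\mathbb R}^{\#\mathrm P_{\mathbb R}^\dagger}$. A single query suffices, and it asks only for the number of connected components of the real zero set of a polynomial of degree at most 8.

**Theorem C.** There is an absolute constant $j$ such that $\Sigma_k\mathbb R\subseteq\mathsf C_j\mathsf P$ for every $k$.

Theorem B solves the problem of Basu and Zell. Theorem A is stronger, since its oracle only counts the points of a finite set defined by an $\mathrm{NP}_{\mathbb R}$ predicate. Classically, the corresponding oracle is equivalent to $\#\mathrm P$ [TW]. We do not prove this equivalence over ℝ. So we do not settle the version of Toda's theorem for Meer's class $\#\mathrm P_{\mathbb R}$ [Mee, BC], which uses deterministic predicates. Theorem A reduces that version to counting the points of a finite projection.

### Method

Parusiński and Szafraniec [PS] express the Euler characteristics of the fibres of a real algebraic family as a finite sum of signs. They avoid choosing a small number for each fibre. Instead they subtract a high power, as in $f-t^{2d+1}$ or $f-\|y\|^{2k}$, and pass to critical points. This works because the Łojasiewicz exponent is uniform in the parameters, although the Łojasiewicz constant is not.

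This is the idea we take from [PS]. The uniform exponent has polynomially many bits, so the power can be computed by repeated squaring. We use such powers to remove noncompactness (§3) and to make all quantifiers range over finite sets (§4). We then show that a short existential formula can isolate a point in any nonempty subset of such a set (§5). With this isolation theorem, Toda's combinatorial argument applies (§6).

## 2. Conventions and standard facts

Put $I=[0,1]$. A *term* is an arithmetic circuit with operations $+,-,\times$ and constants $0,1$. A *formula* is a first-order formula over ℝ whose atoms compare terms. Thus formulas contain no real constants, and $t^K$ has size polynomial in $\log K$. In §§2–6, "compute" means compute in Turing polynomial time.

A *finite family* is an existential formula $W(a,w)$ such that the set $W(a)$ of tuples $w$ satisfying it is finite for every real tuple $a$. The sets of existential witnesses may be infinite.

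**(F1)** [BCSS] For a polynomial-time real machine without constants, one can compute from $1^n$ an existential formula defining its accepted inputs of length $n$. Every existential formula can be rewritten in polynomial time as $\exists z\,(F=0)$, where $F\ge0$ is an integer polynomial of degree at most 4.

**(F2)** [BPR, Theorem 14.16] Fix $k$. A formula of size $s$ with at most $k$ quantifier blocks is equivalent to a Boolean combination of sign conditions on at most $H=2^{s^{O(1)}}$ nonzero integer polynomials. Each has degree at most $H$, and the absolute values of its coefficients sum to at most $2^H$.

Now fix some of the free variables to real values, and discard the polynomials that become identically zero. Truth is locally constant wherever none of the remaining polynomials vanishes. Taking their product gives:

**(F3)** If the resulting set has empty interior, it lies in the zero set of a nonzero real polynomial of degree at most $H^2$.

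Applying (F3) to coordinate projections shows that a finite family of size $s$ satisfies $|W(a)|\le2^{s^{O(1)}}$.

We also use semialgebraic choice, semialgebraic dimension, and the fact that a semialgebraic function is $C^1$ outside a closed set of smaller dimension [vdD].

## 3. Removing noncompactness

A *minimax function of depth $r$* is an expression
$$v(a)=\operatorname*{ext}_{y^1\in I^{m_1}}\cdots\operatorname*{ext}_{y^r\in I^{m_r}}P(a,y^1,\dots,y^r),$$
where $P$ is a term and each ext is min or max. Such a function is semialgebraic and locally Lipschitz. Its graph is defined by a formula with at most $2r$ quantifier blocks. All depths below are bounded by constants, on which the polynomial time bounds may depend.

**Lemma 1 (uniform exponent).** From a minimax function $v(a,t)$ one can compute an integer $K\ge1$, in binary, with the following property. If $v(a,t)>0$ for all $t\in(0,1]$, then there is $\eta\in(0,1]$, depending on $a$, such that $v(a,t)\ge\eta t^K$ for all $t\in I$.

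*Proof.* By (F3), the graph of $v(a,\cdot)$ lies in the zero set of a nonzero polynomial $q(t,c)$ of degree at most $K=H^2$. Divide $q$ by the largest power of $c$ that divides it. It still vanishes on the graph over $(0,1]$, and now $q(t,0)\not\equiv0$. For small $t>0$ and suitable constants $\gamma,C>0$,
$$\gamma t^K\le|q(t,0)|=|q(t,0)-q(t,v(a,t))|\le C\,v(a,t).$$
Continuity and compactness handle the rest of $I$. ∎

**Proposition 2.** Let $L$ be as in Theorem A. From $1^n$ one can compute a minimax function $g(x,t)$, of depth depending only on $L$, with the following property. For each $x\in\mathbb R^n$ and all sufficiently small $t>0$, we have $g(x,t)<0$ if $x\in L$, and $g(x,t)>0$ if $x\notin L$.

*Proof.* Every real number has the form $(p-q)/r$ with $p,q,r\in I$ and $r\neq0$. The machine can decode such triples, reading 0 when $r=0$. So we may assume that the quantifiers defining $L$ range over cubes $I^m$.

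Say that a minimax function $v$ *represents* the set
$$\{a:\ \exists t\in(0,1]\ \ v(a,t)\le0\}.$$

By (F1), the set accepted by the machine is $\{a:\exists z\in\mathbb R^l\ F(a,z)=0\}$. It is represented by
$$\min_{p,q\in I^l}\ t^4F\bigl(a,(p-q)/t\bigr).$$
The expression being minimized is a polynomial, because $\deg F\le4$.

If $v(a,y,t)$ represents $S$, then $\min_{y\in I^m}v$ represents $\{a:\exists y\in I^m\ (a,y)\in S\}$.

If $v(a,t)$ represents $S$, then the complement of $S$ is represented by
$$v'(a,\eta)=\max_{t\in I}\bigl(\eta t^K-v(a,t)\bigr).$$
Indeed, $a\notin S$ means that $v(a,\cdot)>0$ on $(0,1]$. By Lemma 1, this is equivalent to $v'(a,\eta)\le0$ for some $\eta\in(0,1]$.

A bounded number of these steps gives a function $v$ representing $L\cap\mathbb R^n$. Put
$$u(x,t)=\min_{b\in I}v\bigl(x,t+(1-t)b\bigr).$$
If $x\in L$, then $u(x,t)\le0$ for small $t>0$. Otherwise $u(x,\cdot)>0$ on $(0,1]$. Let $K'$ be the exponent given by Lemma 1 for $u$. Then $g=u-t^{K'+1}$ has the required property. ∎

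## 4. Making the quantifiers finite

Write $\partial f$ for the Clarke subdifferential of a locally Lipschitz function. We use these facts from [Cl, Chapter 2].

- The set $\partial f(y)$ is the convex hull of the limits of gradients $\nabla f(y_\nu)$ with $y_\nu\to y$. The points $y_\nu$ may be required to avoid any given null set.
- The map $\partial f$ is locally bounded and has closed graph.
- We have $\partial(-f)=-\partial f$, $\partial(f+h)\subseteq\partial f+\partial h$, and $\partial(fh)\subseteq h\,\partial f+f\,\partial h$.
- At a local maximum of $f$ on a closed convex set, $\partial f$ meets the outer normal cone of that set.

The next lemma encloses the subdifferential in an existentially defined set that still obeys the chain rule. Compare the conservative fields of Bolte and Pauwels [BP].

**Lemma 3.** From a minimax function $v(a,y)$, with $y\in\mathbb R^m$, one can compute an existential formula defining sets $\Gamma_a\subseteq\mathbb R^m\times\mathbb R\times\mathbb R^m$ such that, for every $a$:

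1. If $p$ is a Clarke subgradient of $v(a,\cdot)$ at $y$, then $(y,v(a,y),p)\in\Gamma_a$.
2. Every semialgebraic map $t\mapsto(y(t),c(t),p(t))$ from an interval to $\Gamma_a$ satisfies $\dot c=p\cdot\dot y$ at all but finitely many $t$.

*Proof.* We suppress $a$ and use induction on the depth. At depth zero take $\Gamma=\{(y,P(y),\nabla P(y))\}$. The derivatives of $P$ have circuits of polynomial size.

For the induction step, changing signs reduces us to $v(y)=\max_{z\in I^l}\tilde v(y,z)$. Let $\tilde\Gamma$ be the set constructed for $\tilde v$ in the variables $(y,z)$. Define
$$\Gamma'=\bigl\{(y,c,p):\ \exists z\in I^l\ \exists q\ \ ((y,z),c,(p,q))\in\tilde\Gamma,\ \ q_iz_i(1-z_i)=0\ \text{for all }i\bigr\}.$$
Let $\Gamma$ consist of the triples $(y,c,p)$ for which $p$ is a convex combination of $m+1$ vectors $p_j$ with $(y,c,p_j)\in\Gamma'$. The formula grows polynomially at each of the boundedly many steps.

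*Property 1.* Suppose first that $v$ is $C^1$ near $y$, and let $z$ attain the maximum. The function $\tilde v-v$ attains its maximum on $\mathbb R^m\times I^l$ at $(y,z)$. Hence
$$(\nabla v(y),q)\in\partial\tilde v(y,z)$$
for some $q$ normal to $I^l$ at $z$. Such a $q$ satisfies $q_iz_i(1-z_i)=0$.

These points $y$ have null complement. Take a sequence of them with $y_\nu\to y$ and $\nabla v(y_\nu)\to p$. By local boundedness, the corresponding pairs $(z_\nu,q_\nu)$ have a subsequence converging to some $(z,q)$. In the limit,
$$\tilde v(y,z)=v(y),\qquad (p,q)\in\partial\tilde v(y,z),\qquad q_iz_i(1-z_i)=0.$$
Thus $(y,v(y),p)\in\Gamma'$. Carathéodory's theorem now gives property 1.

*Property 2.* Given a semialgebraic curve in $\Gamma'$, choose $z(t)$ and $q(t)$ semialgebraically. Outside a finite set, all these functions are differentiable and $\dot c=p\cdot\dot y+q\cdot\dot z$. If $q_i(t)\ne0$, then $z_i(t)\in\{0,1\}$ is an extreme value of $z_i$, so $\dot z_i(t)=0$. Thus $\dot c=p\cdot\dot y$.

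For a curve in $\Gamma$, choose the $p_j(t)$ semialgebraically. Then $\dot c=p_j\cdot\dot y$ for every $j$, and hence $\dot c=p\cdot\dot y$. ∎

**Lemma 4 (sampling).** From a minimax function $v(a,y)$, with $y\in\mathbb R$, one can compute a finite family of nonempty sets $W(a)\subset(0,1)$ such that $W(a)$ meets every connected component of $\{y\in(0,1):v(a,y)\ne0\}$.

*Proof.* Take $\Gamma_a$ from Lemma 3, and let $G_a$ be its projection to the $(y,c)$-plane. Each vertical fibre of $G_a$ is finite. Otherwise there would be a curve in $\Gamma_a$ with $y$ constant and $c(t)=t$, contrary to property 2. By (F3), $G_a$ lies in the zero set of a nonzero polynomial $q_a$ of degree at most $K$, where $K\geq1$ is independent of $a$ and computable in binary.

Put $h(y)=y^K(1-y)$ and
$$W(a)=\{\tfrac12\}\cup\bigl\{y\in(0,1):\ \exists c\ne0\ \exists p\ \ (y,c,p)\in\Gamma_a,\ \ p\,h(y)+c\,h'(y)=0\bigr\}.$$

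Let $J$ be one of the components in the statement. The function $vh$ is nonzero on $J$ and vanishes at both endpoints. It therefore has an extremum at some $y\in J$, where $0\in h\,\partial v+vh'$. By property 1, $y\in W(a)$.

Suppose that $W(a)$ is infinite, so that it contains an interval. Choose $c(y)\ne0$ and $p(y)$ semialgebraically. On a subinterval, property 2 gives $c'=p$, so $(ch)'=0$. Thus $c(y)h(y)=\kappa$ there, for a constant $\kappa\ne0$.

The polynomial $c\,h(y)-\kappa$ is irreducible, since it is linear in $c$ with coprime coefficients. It has infinitely many zeros in common with $q_a$, so it divides $q_a$. But its degree is $K+2$, a contradiction. ∎

**Proposition 5.** Let $L$ be as in Theorem A. From $1^n$ one can compute a definition of $L\cap\mathbb R^n$ of the form
$$Q_1w^1\in W_1(x)\ \cdots\ Q_rw^r\in W_r(x,w^1,\dots,w^{r-1}):\ \theta(x,w^1,\dots,w^r).\tag{1}$$
Here the $W_i$ are finite families, $\theta$ is quantifier-free, and $r$ depends only on $L$.

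*Proof.* Take $g$ from Proposition 2. List its bound variables individually as $y_1,\dots,y_m$. Let $g_i(x,t,y_1,\dots,y_i)$ be the minimax function obtained by deleting the first $i$ one-variable extremum operators. Thus $g_0=g$ and $g_m=P$ is a term. No $g_i$ has greater depth than $g$.

Apply Lemma 4 to $g_i$ in the variable $y_i$, obtaining $Y_i(x,t,y_1,\dots,y_{i-1})$. Let $Q_i$ be $\exists$ if $y_i$ is minimized and $\forall$ if it is maximized. Consider
$$\Psi(x,t):\qquad Q_1y_1\in Y_1\cdots Q_my_m\in Y_m:\ P<0.$$

We claim that $\Psi$ is true if $g<0$ and false if $g>0$. Suppose $g_{i-1}<0$.

- If $y_i$ is maximized, every choice of $y_i$ gives $g_i<0$.
- If $y_i$ is minimized, continuity gives a point of $(0,1)$ where $g_i<0$. The sampling property then gives such a point in $Y_i$.

The case $g_{i-1}>0$ is symmetric, and the claim follows by induction.

Apply Lemma 4 also to $g$ in the variable $t$, obtaining $Y_0(x)$. By Proposition 2, the set $\{t\in(0,1):g(x,t)\neq0\}$ has a component of the form $(0,\beta)$. This component meets $Y_0(x)$, so it contains $\min Y_0(x)$. Hence
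$$x\in L\iff\exists t\in Y_0(x)\ \forall t'\in Y_0(x):\ t\le t'\ \wedge\ \Psi(x,t).$$

All ranges are nonempty, so $t\le t'$ can be moved into the quantifier-free part. Finally, merge consecutive quantifiers of the same kind. The range of a merged quantifier is defined by the conjunction of the individual range formulas, and is again a finite family. The number of blocks is at most the depth of $g$ plus two. ∎

## 5. Isolation over the reals

Points of $W(a)$ can be arbitrarily close together, so rounding to a fixed precision does not distinguish them. We use other points of $W(a)$ as reference points and as units of length.

**Theorem 6 (isolation).** There is a polynomial $p$ with the following property. Let $W$ be a finite family of size $s$, let $a\in\mathbb R^n$, and let $A\subseteq W(a)$ be any nonempty subset. Then some existential formula $\tau$ of size at most $p(s)$ satisfies
$$|\{w\in A:\tau(a,w)\}|=1.$$

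The formula $\tau$ may depend on $a$ and $A$. Like all our formulas, it is a finite string without real constants.

It suffices to treat $W(a)\subset\mathbb R$. For tuples, first isolate a value of the first coordinate. Then isolate a value of the second coordinate among the remaining points, continue in this way, and take the conjunction.

Fix $a$, write $W=W(a)$, and assume $|W|\ge2$. Put
$$\Delta=\{|w-w'|:w,w'\in W,\ w\ne w'\},\qquad\Lambda=\log_2\Delta.$$
Choose an integer $N=2^{s^{O(1)}}$ bounding $|W|$ and $|\Lambda|$, and set $\varepsilon=1/(12N)$.

Call $X\subseteq\mathbb R$ *short* if an existential formula of size $s^{O(1)}$ defines it at the parameter $a$. Call $X$ *log-short* if $\{2^x:x\in X\}$ is short. The constructions below are nested a bounded number of times, so all implied exponents are absolute.

A *gauge* for $\sigma>0$ is a nonempty subset of $[\sigma,(1+\varepsilon)\sigma]$.

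**Lemma 7.** If some nonempty finite short set $S$ lies in $[\sigma/2,2\sigma]$, then $\sigma$ has a short gauge.

*Proof.* Let $\alpha=\min S$ and $\beta=\max S$. Choose rationals $\rho,\theta$ with $O(\log N)$ bits such that
$$\frac{\beta/\alpha}{1+\varepsilon/3}\le\rho\le\frac\beta\alpha,\qquad \sigma\le\theta\alpha\le(1+\varepsilon/3)\sigma.$$
The set $\{\theta z:\ z\in S,\ \exists z'\in S\ \ z'\ge\rho z\}$ is short and contains $\theta\alpha$. Every admissible $z$ lies in $[\alpha,(1+\varepsilon/3)\alpha]$. Since $(1+\varepsilon/3)^2\le1+\varepsilon$, this set is a gauge. ∎

**Lemma 8.** Let $X$ be short with $|X|\le N$, let $b\in X$, and let $S$ be a short gauge for $\sigma$. Then some short set contains $b$ and contains no $y$ with $\sigma\le|y-b|\le2\sigma$.

*Proof.* Let $b^+$ be the least element of $X$ such that $b^+\ge b$ and $X\cap(b^+,b^++3\sigma]=\emptyset$. Then $b^+-b\le3N\sigma$. Round $(b^+-b)/\sigma$ down to a multiple $\theta$ of $1/4$. Since $\theta\varepsilon\le1/4$, every $\tilde\sigma\in S$ satisfies
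$$|\theta\tilde\sigma-(b^+-b)|\le\sigma/4.$$
Consider the following condition on $y$:
$$\exists z\in X\ \exists\tilde\sigma\in S:\quad|z-y-\theta\tilde\sigma|\le\tilde\sigma/4.$$

It holds for $y=b$, with $z=b^+$. If it held for $y=b+h$ with $\sigma\le h\le2\sigma$, then
$$|z-b^+-h|\le\sigma/4+\tilde\sigma/4<\sigma.$$
This would put $z$ in $(b^+,b^++3\sigma)$, which contains no point of $X$.

The reflected construction excludes $[b-2\sigma,b-\sigma]$. Take the conjunction of the two conditions. ∎

**Lemmas 7 and 8 also hold with "log-short" in place of "short" throughout.** Their constructions use only existential quantifiers, membership in the given sets, and homogeneous linear relations whose rational coefficients have $O(\log N)$ bits. Replace each variable $z$ by a positive variable $Z=2^z$. After denominators are cleared, each linear relation becomes a comparison of two monomials. Their exponents have $O(\log N)$ bits, so they are terms of polynomial size.

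To construct gauges, we show that ratios of distances occur at few scales. Let
$$E=\{1\}\cup\{\lambda-\lambda':\lambda,\lambda'\in\Lambda,\ \lambda-\lambda'\ge1\}.$$
Set $e_0=1$. As long as possible, let $e_{i+1}$ be the least element of $E$ that is at least $2e_i$. This produces $e_0,\dots,e_q$, and the disjoint intervals $[e_i,2e_i)$ cover $E$.

The next lemma is a quantitative form of the classical bound on the rank of a valuation by the transcendence degree.

**Lemma 9.** $q\le s^{O(1)}$.

*Proof.* Let the parameter $a$ vary. The sets
$$R(a)=\{2\}\cup\{d/d':d,d'\in\Delta(a),\ d\ge2d'\}$$
form a finite family of size $s^{O(1)}$, and $R(a)=\{2^e:e\in E(a)\}$. The set
$$\bigcup_{a\in\mathbb R^n}R(a)^{n+1}\subset\mathbb R^{n+1}$$
is the projection of a set with finite fibres over $\mathbb R^n$. It therefore has dimension at most $n$. It also has an existential definition of size $s^{O(1)}$ without parameters. By (F2), each of its points is a zero of a nonzero integer polynomial $Q$ of degree at most $H$ whose coefficients have absolute sum at most $2^H$. Here $H=2^{s^{O(1)}}$.

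Put $t=\lceil\log_2(4H)\rceil$ and suppose that $q\ge(n+1)t$. The numbers $f_i=e_{(i+1)t}$, for $0\le i\le n$, satisfy $f_0\ge4H$ and $f_{i+1}\ge4Hf_i$. Choose $Q$ as above vanishing at $(2^{f_0},\dots,2^{f_n})$.

Let $\mu$ be the lexicographically largest exponent vector of $Q$, with the last coordinate most significant. For any other exponent vector $\mu'$ of $Q$, let $j$ be the last index where the two differ. With $f_{-1}=0$,
$$(\mu-\mu')\cdot f\ge f_j-Hf_{j-1}\ge\tfrac34f_j>H.$$
So at this point the monomial with exponent $\mu$ exceeds every other monomial by a factor greater than $2^H$. Its coefficient is a nonzero integer, so $Q$ cannot vanish there. This contradiction gives $q<(n+1)t$. ∎

**Lemma 10.** Every $d\in\Delta$ has a short gauge.

*Proof.* The sets $\Lambda$ and $E$ are log-short. Consider all sequences $e'_0,\dots,e'_q$ in $E$ with $e'_{i+1}\ge2e'_i$. Such a sequence has at most one term in each of the $q+1$ intervals $[e_i,2e_i)$. Hence $e'_i\in[e_i,2e_i)$ for every $i$.

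The set of possible $i$-th terms is finite and contains $e_i$. By Lemma 9 it is log-short. Lemma 7 therefore gives a log-short gauge for each $e_i$.

Let $\lambda=\log_2d$. Apply the logarithmic version of Lemma 8 with $X=\Lambda$, $b=\lambda$ and $\sigma=e_i$, separately for each $i$. Intersect the $q+1$ resulting sets with $\Lambda$. The intersection is log-short and contains $\lambda$.

If $\lambda'\in\Lambda$ and $|\lambda'-\lambda|\ge1$, then $|\lambda'-\lambda|$ belongs to $E$, and hence to some $[e_i,2e_i)$. So $\lambda'$ is not in the intersection. Exponentiating gives a nonempty finite short subset of $(d/2,2d)$. Now apply Lemma 7. ∎

*Proof of Theorem 6.* Suppose $|A|\ge2$, and put $\sigma=(\max A-\min A)/2$. Since $2\sigma\in\Delta$, Lemma 10 and division by two give a short gauge for $\sigma$.

One of the two closed halves of $[\min A,\max A]$ contains at least half of $A$. Let $b$ be the endpoint of $[\min A,\max A]$ outside that half. Lemma 8, with $X=W$, gives a short set that contains $b$ and misses that half.

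Intersect $A$ with this set and repeat. After at most $\log_2N$ steps, exactly one point remains. Each step uses a new formula that refers only to $W$, and not to the formulas of earlier steps. The conjunction therefore has size $s^{O(1)}$. ∎

## 6. Proofs of Theorems A and B

A *count* is a function $a\mapsto|W(a)|$, presented by a finite family $W$. The indicator function of a quantifier-free formula is a count. Counts are effectively closed under three operations:

- sums, by tagged disjoint unions;
- products, by Cartesian products;
- summation $\sum_{w\in W(a)}f(a,w)$ over a finite family, by taking pairs.

In particular, we may sum over any existentially defined subset of $\{0,1\}^p$.

We use the Valiant–Vazirani lemma [VV] in the following form. There are an integer $C$ and a polynomial-time predicate $h(\omega,u)$ with this property: for every nonempty $B\subseteq\{0,1\}^p$, a random string $\omega$ of length $p^{O(1)}$ makes $h(\omega,u)$ true for exactly one $u\in B$ with probability at least $1/(Cp)$.

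**Lemma 11.** Fix $r$. From a formula $\psi(a)$ of the form (1) and an integer $j$ in unary, one can compute a count $f(a,\rho)$ such that, for every real $a$,
$$\Pr_{\rho\in\{0,1\}^\ell}\bigl[f(a,\rho)\not\equiv\mathbf 1_\psi(a)\pmod2\bigr]\le2^{-j}.$$

*Proof.* We use induction on $r$. The case $r=0$ is immediate, and negation is handled by adding 1. It remains to treat
$$\psi(a)=\exists w\in W(a)\ \psi'(a,w).$$

Compute a bound $N$ on $|W(a)|$ that is independent of $a$. Take a count $f'$ for $\psi'$ with error at most $2^{-j-1}/N$. Fix $a$. With probability at least $1-2^{-j-1}$, the random string $\rho'$ gives the correct parity for all $w\in W(a)$ simultaneously. Assume that it does.

Encode the formulas of Theorem 6 by strings $u\in\{0,1\}^p$ of polynomial length. A real machine can check a witness for the formula encoded by $u$. Hence (F1) gives a single existential formula $U(u,a,w)$ saying that $u$ encodes an existential formula true at $(a,w)$. Define the count
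$$b_u=\sum_{w\in W(a),\ U(u,a,w)}f'(a,w,\rho').$$
If $\psi(a)$ is false, every $b_u$ is even. If it is true, Theorem 6 applied to $A=\{w\in W(a):\psi'(a,w)\}$ shows that some $b_u$ is odd.

Take independent random strings $\omega_1,\dots,\omega_T$, where $T=Cp(j+1)$. Put $\rho=(\rho',\omega_1,\dots,\omega_T)$ and
$$f(a,\rho)=1+\prod_{i=1}^T\Bigl(1+\sum_{u:\ h(\omega_i,u)}b_u\Bigr).$$
This is a count of polynomial size. If all $b_u$ are even, then $f$ is even. Otherwise each inner sum is odd with probability at least $1/(Cp)$, independently. Then $f$ is odd except with probability at most $e^{-j-1}$. The total error is at most $2^{-j}$. ∎

*Proof of Theorem A.* Apply Proposition 5, and then Lemma 11 with $j=2$. We use Toda's polynomial $\varphi(z)=3z^4+4z^3$ [To]. It is divisible by $z^2$, and
$$\varphi(z)+1=(z+1)^2(3z^2-2z+1).$$
Let $\Phi$ be its $\lceil\log_2(\ell+1)\rceil$-fold iterate. Modulo $2^{\ell+1}$, the value $\Phi(z)$ is $0$ for even $z$ and $-1$ for odd $z$.

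Each application of $\varphi$ uses a constant number of copies of the preceding count. Thus
$$\sum_{\rho\in\{0,1\}^\ell}\Phi(f(x,\rho))$$
is a count $|W(x)|$ whose formula can be computed in polynomial time. The least nonnegative residue of $-|W(x)|$ modulo $2^{\ell+1}$ is the number of $\rho$ for which $f(x,\rho)$ is odd. That number is at least $\frac34 2^\ell$ if $x\in L$, and at most $\frac14 2^\ell$ otherwise. Finally, (F1) puts $W$ in the required form. ∎

*Proof of Theorem B.* Treat the real constants of the machine as extra input coordinates. Clock the machine and let it reject on division by zero, so that it is defined for all values of those coordinates. Theorem A now applies. With $z,z'\in\mathbb R^l$, put
$$Z_x=\{(w,z,z'):\ F(x,w,z)\,F(x,w,z')=0\}.$$

Let $V_w=\{z:F(x,w,z)=0\}$. The fibre of $Z_x$ over $w$ is
$$(V_w\times\mathbb R^l)\cup(\mathbb R^l\times V_w).$$
It is empty if $w\notin W(x)$. Otherwise it is path connected. Indeed, fix $v_0\in V_w$. A point $(v,z')$ with $v\in V_w$ is joined by segments within the fibre to $(v,v_0)$ and then to $(v_0,v_0)$. Points of the second set are treated symmetrically.

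Since $W(x)$ is finite, $Z_x$ has exactly $|W(x)|$ components. Membership in $Z_x$ is decidable in polynomial time, so one $\#\mathrm P^\dagger_{\mathbb R}$ query returns this number. It is at most $2^{n^{O(1)}}$. A real machine can therefore extract its binary digits and apply the test of Theorem A in polynomial time. ∎

## 7. Proof of Theorem C

For binary inputs, Theorem A reduces every $\Sigma_k\mathbb R$ in Turing polynomial time to one problem, which does not depend on $k$:

> Given a nonnegative integer polynomial $F(w,z)$ of degree at most 4 such that $W=\{w:\exists z\ F(w,z)=0\}$ is finite, compute $|W|$.

It suffices to solve this problem with an oracle in a fixed level of the counting hierarchy.

Let $s$ be the input size. Consider arrays of $2^{s^{O(1)}}$ integers, each with $2^{s^{O(1)}}$ bits. Call such an array *accessible* if the sign and any specified bit of any specified entry can be decided in a fixed level of the counting hierarchy. We use three known facts. The last two come from recent preprints and are needed only in this section.

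**(C1)** Comparison, division, iterated addition and iterated multiplication of integers are in uniform $\mathrm{TC}^0$ [HAB]. By Kronecker substitution, so are iterated sums and products of dense polynomials in a bounded number of variables. Uniform $\mathrm{TC}^0$ computations, applied in parallel over indices of polynomial length, preserve accessibility [Mei, §2.1].

**(C2)** The resultant of two dense univariate integer polynomials is computable in uniform $\mathrm{TC}^0$ [Mei, §2.5].

**(C3)** Let $g_1,\dots,g_n$ be integer polynomials of degree at most 3, given by circuits. The characteristic polynomial of multiplication by $y_i$ on $\mathbb Q[y]/(y_1^5-g_1,\dots,y_n^5-g_n)$ is a monic integer polynomial with accessible coefficients [Mei, §§2.4–2.5]; see also [OAI, §3].

The next lemma uses Newman's approximation to the sign function [Ne] and a variant of the ordered root labels in [Mei, §3.3].

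**Lemma 12.** Given a dense monic integer polynomial $q$ and an integer $\nu$ in unary, uniform $\mathrm{TC}^0$ circuits can compute a list of rationals that contains a $2^{-\nu}$-approximation to every real root of $q$.

*Proof.* Let $\alpha_1,\dots,\alpha_D$ be the complex roots, with multiplicity. Consider $\zeta=1+k\sqrt{-1}$ for integers $0\le k\le D^2$, and put $\gamma=1/(2D^2+3)$.

For a nonzero root difference $d$, at most one $k$ satisfies $|\operatorname{Re}(\zeta d)|<\gamma|d|$. Two such values would give $|\operatorname{Im}d|<2\gamma|d|$ and $|\operatorname{Re}d|<(2D^2+1)\gamma|d|$, which is impossible. So for some $k$, all nonzero numbers $z=\zeta(\alpha_i-\alpha_j)$ satisfy
$$|\operatorname{Re}z|\ge\kappa|z|,\qquad\kappa=\gamma/(D^2+1).$$
Fix this $k$. Standard root bounds give a polynomially bounded $B$ such that $|\alpha_i|\le2^B$ and $2^{-B}\le|z|\le2^B$ for all these $z$.

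Put
$$P(z)=\prod_{j=-B}^B(z+2^j)^m,\qquad S(z)=\frac{P(z)-P(-z)}{P(z)+P(-z)}.$$
Let $z$ be one of the numbers above with $\operatorname{Re}z>0$. Every factor of $P(-z)/P(z)$ has modulus at most 1. For $t=2^j\in[|z|,2|z|]$,
$$\frac{|t-z|^2}{|t+z|^2}=1-\frac{4t\operatorname{Re}z}{|t+z|^2}\le1-\frac\kappa2.$$
Since $S$ is odd, a polynomially large $m$ makes $S(z)$ differ from $\operatorname{sgn}\operatorname{Re}z$ by at most $1/(4D)$ at all the numbers $\zeta(\alpha_i-\alpha_j)$, including zero.

Define $\rho(T)=\sum_jS(\zeta(T-\alpha_j))$. Then $\rho(\alpha_i)$ is within $1/4$ of the integer
$$r_i=\sum_j\operatorname{sgn}\operatorname{Re}\bigl(\zeta(\alpha_i-\alpha_j)\bigr)\in[-D,D].$$
This integer increases strictly with $\operatorname{Re}(\zeta\alpha_i)$, so distinct roots have distinct labels $r_i$.

For an integer $r\in[-D,D]$ and $m'\ge2$, put
$$\omega(T)=\bigl(1+(2\rho(T)-2r)^{m'}\bigr)^{-1}.$$
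The value $\omega(\alpha_i)$ is within $2(2/3)^{m'}$ of 1 if $r_i=r$, and of 0 otherwise. So for polynomially large $m'$, the quotient
$$\sum_i\alpha_i\,\omega(\alpha_i)\Big/\sum_i\omega(\alpha_i)$$
is within $2^{-\nu}$ of the root labelled $r$, if there is one. Output its real part for every $k$ and $r$, using 0 if a denominator vanishes.

It remains to compute these sums over roots. For polynomials $A$ and $C$, write
$$\operatorname{Res}(q,C+tA)=\prod_j\bigl(C(\alpha_j)+tA(\alpha_j)\bigr)=c_0+c_1t+\cdots.$$
Then $\sum_jA(\alpha_j)/C(\alpha_j)=c_1/c_0$ whenever $c_0\neq0$. After clearing denominators, treat $t$, $T$ and $\sqrt{-1}$ as three indeterminates. Kronecker substitution reduces the computation to (C2).

One round computes $\rho$ as a rational function. For the $k$ fixed above, its denominator is nonzero at every root. A second round computes the two final sums. All degrees and bit lengths are polynomial. ∎

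*Proof of Theorem C.* By (F2) and Cauchy's root bound, we have the following principle. Suppose a formula in one free variable has size $s^{O(1)}$, has boundedly many blocks, and holds for all sufficiently large values. Then it holds at $2^{2^{s^c}}$ for a suitable constant $c$. This number is a term of polynomial size.

Write $y=(w,z)\in\mathbb R^n$. Apply the principle three times to choose $R$, $1/\delta$ and $M$, in that order, so that:

1. Every $w\in W$ extends to a zero $y$ of $F$ with $\sum y_i^6<R$.
2. Distinct points of $W$ are more than $4\delta$ apart.
3. For $G(y)=\sum y_i^6+6MF(y)$, every point of $X=\{G\le R+1\}$ has its $w$-part at distance less than $\delta$ from some point of $W$.

Condition 3 holds for all large $M$, because $F$ is positive on the compact set where $\sum y_i^6\le R+1$ and $\operatorname{dist}(w,W)\ge\delta$.

The compact set $X$ splits into relatively open and closed pieces $X_w$, one for each $w\in W$. Two points of $X$ lie in the same piece exactly when their $w$-parts are less than $2\delta$ apart.

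By condition 1, the minimum of $G$ on $X_w$ is less than $R$. It is therefore attained at an interior point, which solves
$$y_i^5+M\,\partial_iF(y)=0\qquad(1\le i\le n).$$
The $i$-th coordinate of any solution is a root of the $i$-th characteristic polynomial in (C3). By Lemma 12 and (C1), there is an accessible list $Y$ of rationals that approximates all coordinates of all real solutions to within $2^{-\nu}$, for any prescribed $\nu=2^{s^{O(1)}}$.

On the unit neighbourhood of $X$, the gradient of $G$ is bounded by $2^{2^{s^{O(1)}}}$. For a suitable $\nu$, the segment from each minimizer to its approximation in $Y^n$ therefore stays in $X$. Hence $Y^n$ meets every piece $X_w$.

The points of $Y^n$ have indices of polynomial length. By (C1), a fixed level of the counting hierarchy decides whether an indexed point lies in $X$, and whether two such points lie in the same piece. The number $|W|$ equals the number of indices whose point lies in $X$ and shares its piece with no point of smaller index. Computing it takes one further universal quantifier and one count. The resulting level is an absolute constant. ∎

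## References

[AGS] R. Andrews, A. Garg, É. Schost, *Hilbert's Nullstellensatz is in the counting hierarchy*, arXiv:2602.17904.

[Ba] S. Basu, *A complex analogue of Toda's theorem*, Found. Comput. Math. 12 (2012); arXiv:0912.2652.

[BaP] S. Basu, D. Patel, *Connectivity of joins, cohomological quantifier elimination, and an algebraic Toda's theorem*, arXiv:1812.07483.

[BC] P. Bürgisser, F. Cucker, *Counting complexity classes for numeric computations II*, J. Complexity 22 (2006); arXiv:cs/0312007.

[BCSS] L. Blum, F. Cucker, M. Shub, S. Smale, *Complexity and Real Computation*, Springer, 1998.

[BP] J. Bolte, E. Pauwels, *Conservative set valued fields, automatic differentiation, stochastic gradient methods and deep learning*, Math. Program. 188 (2021).

[BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[BZ] S. Basu, T. Zell, *Polynomial hierarchy, Betti numbers and a real analogue of Toda's theorem*, Found. Comput. Math. 10 (2010); arXiv:0812.1200.

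[Cl] F. H. Clarke, *Optimization and Nonsmooth Analysis*, Wiley, 1983.

[HAB] W. Hesse, E. Allender, D. A. M. Barrington, *Uniform constant-depth threshold circuits for division and iterated multiplication*, J. Comput. System Sci. 65 (2002).

[Mee] K. Meer, *Counting problems over the reals*, Theoret. Comput. Sci. 242 (2000).

[Mei] A. Meiburg, *∃ℝ ⊆ CH*, arXiv:2610.10514.

[Ne] D. J. Newman, *Rational approximation to |x|*, Michigan Math. J. 11 (1964).

[OAI] OpenAI, *Existential–universal real sentences in the counting hierarchy*, preprint, October 2026, github.com/openai/math.

[PS] A. Parusiński, Z. Szafraniec, *Algebraically constructible functions and signs of polynomials*, Manuscripta Math. 93 (1997).

[SS] M. Schaefer, D. Štefankovič, *Beyond the existential theory of the reals*, arXiv:2210.00571. This paper also uses effective Łojasiewicz inequalities to obtain normal forms, in the bit model.

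[To] S. Toda, *PP is as hard as the polynomial-time hierarchy*, SIAM J. Comput. 20 (1991).

[TW] S. Toda, O. Watanabe, *Polynomial-time 1-Turing reductions from #PH to #P*, Theoret. Comput. Sci. 100 (1992).

[vdD] L. van den Dries, *Tame Topology and O-minimal Structures*, Cambridge University Press, 1998.

[VV] L. G. Valiant, V. V. Vazirani, *NP is as easy as detecting unique solutions*, Theoret. Comput. Sci. 47 (1986).
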